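\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title[Local decay for $N$ particles in low dimensions]{On the $N$-body Schr\"odinger equation in one and two dimensions: local decay and zero energy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the large time asymptotics, in weighted $L^2$ spaces, of the Schr\"odinger evolution of $N$ particles on the line or in the plane when zero energy is regular. The masses are arbitrary, and the pair potentials are smooth and decay faster than the inverse square. Suppose all pairs interact and the center of mass is removed. Then equal masses on the line decay at the free fermion rate $t^{-(N^2-1)/2}$, however weak the interaction is, and in the plane the rate is $t^{-(N-1)}(\log t)^{-N(N-1)}$. The leading term is a finite rank operator built from zero energy solutions, which we classify. The range of spatial weights is optimal.
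\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Schr\"odinger equation for $N\geq 2$ particles in $\R^d$, $d=1,2$,
\begin{equation*}
i\psi_t=H\psi,\qquad H:=H_0+V,\qquad V(x)=\sum_{ij\in\cE}V_{ij}(x_{ij}),\qquad x_{ij}=x_i-x_j.
\end{equation*}
The masses are $m_1,\dots,m_N>0$ and the center of mass is removed. Thus $H_0=-\Delta$ on the Euclidean space
$$
X=\Big\{x\in(\R^d)^N:\ \sum m_ix_i=0\Big\},\qquad |x|^2=\sum 2m_i|x_i|^2,
$$
of dimension $n=d(N-1)$. The set $\cE$ consists of the $M\geq1$ pairs that interact. For $ij\in\cE$ we assume that $V_{ij}$ is real, smooth, not identically zero, and that
\begin{equation}\label{eq:V}
|\partial^\alpha V_{ij}(r)|\leq C_\alpha\la r\ra^{-\beta-|\alpha|}\quad\text{for some }\beta>2\text{ and all }\alpha,
\end{equation}
where $\la r\ra=(1+|r|^2)^{1/2}$.

When $V=0$, a localized solution leaves every bounded set at the rate $t^{-n/2}$. Our goal is to find the rate for the interacting system. It is decided by the behavior of $H$ at zero energy, the threshold at which the system breaks up into $N$ free particles.

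For $N=2$ this is a classical question. Following Jensen and Kato \cite{JK}, one expands the resolvent at zero. If zero is regular, the decay in low dimensions is faster than the free one. It is $t^{-3/2}$ for $d=1$ and $t^{-1}(\log t)^{-2}$ for $d=2$; see Murata \cite{Mur}, and also \cite{JN,EG}. These expansions use that $V$ is a relatively compact perturbation, which is false for $N\geq3$. For $N$-body operators, local decay is known at energies away from the thresholds \cite{PSS,JMP,Sk,HSS}, and the resolvent has been analyzed at two-cluster thresholds by Wang \cite{W} and by Skibsted and Wang \cite{SW}. We know of no result on the decay rate produced by the $N$-cluster threshold for $N\geq3$ and $d\leq2$, apart from exactly solvable models.

To state the results we need some notation. Let $L^{2,\sigma}=\{\varphi:\la x\ra^\sigma\varphi\in L^2(X)\}$ and $B_L=\{x\in X:|x|<L\}$. We write $\|\cdot\|$ for the $L^2$ norm, and inner products are linear in the second entry.

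\begin{defin}\label{def:reg}
Zero is regular for $H$ if $H\geq\epsilon H_0$ for some $\epsilon>0$.
\end{defin}

This is the usual way to exclude bound states and virtual levels, compare \cite{BBV}. It holds if all $V_{ij}\geq0$, and it also holds for many potentials that change sign, see Remark~\ref{rmk:weak}.

Next we define an exponent $a$, a rate $\gamma(t)$ for $t\geq2$, and functions $J_\Lambda$ indexed by a finite set $\cI$.

\smallskip
\noindent\emph{The case $d=1$.} The hyperplanes $\{x_{ij}=0\}$, $ij\in\cE$, cut $X$ into open convex cones $\Lambda$. Each cone carries a positive harmonic function that vanishes on $\partial\Lambda$ and is homogeneous of some degree $\mu_\Lambda\geq1$. Let $J_\Lambda$ be this function, extended by zero and normalized by $\int J_\Lambda^2e^{-|x|^2/4}dx=1$. Put
$$
\mu=\min_\Lambda\mu_\Lambda,\qquad \cI=\{\Lambda:\mu_\Lambda=\mu\},\qquad a=\frac n2+\mu,\qquad \gamma(t)=t^{-a}.
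$$

\noindent\emph{The case $d=2$.} Fix a smooth function $f\geq1$ on $\R^2$ with $f(r)=\log|r|$ for $|r|\geq3$. The set $\cI$ has a single element $\Lambda$, and
$$
J_\Lambda(x)=(4\pi)^{-n/4}\prod_{ij\in\cE}f(x_{ij}),\qquad a=\frac n2=N-1,\qquad \gamma(t)=t^{-a}\big(\tfrac12\log t\big)^{-2M}.
$$
In both cases $\|J_\Lambda\|_{L^2(B_L)}\approx\gamma(L^2)^{-1/2}$ for large $L$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:V} and that zero is regular. There are linearly independent, positive, smooth solutions $\Omega_\Lambda$, $\Lambda\in\cI$, of $H\Omega_\Lambda=0$ with
\begin{equation}\label{eq:Omega}
\|\Omega_\Lambda-J_\Lambda\|_{L^2(B_L)}=o\big(\gamma(L^2)^{-1/2}\big),\qquad L\to\infty.
\end{equation}
Let $\Pi=\sum_{\Lambda\in\cI}\la\Omega_\Lambda,\cdot\ra\Omega_\Lambda$. Then for every $\sigma>a$,
$$
\big\|e^{-itH}-e^{-i\pi a/2}\gamma(t)\,\Pi\big\|_{L^{2,\sigma}\to L^{2,-\sigma}}=o(\gamma(t)),\qquad t\to+\infty.
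$$
\end{theorem}

The condition $\sigma>a$ cannot be weakened. Even the upper bound $O(\gamma(t))$ fails for $\sigma=a$, see Remark~\ref{rmk:sharp}. When all pairs interact, the theorem reads as follows.
\begin{enumerate}[i)]
\item For equal masses on the line, the cones are the $N!$ orderings of the particles. On each of them $J_\Lambda$ is a multiple of $\prod_{i<j}|x_{ij}|$. Hence
$$\gamma(t)=t^{-(N^2-1)/2},\qquad \operatorname{rank}\Pi=N!.$$
With the free center of mass restored the rate is $t^{-N^2/2}$, compared with $t^{-N/2}$ for $V=0$. If the particles are identical, $\Pi$ has rank one on bosonic states and rank one on fermionic states. So interacting bosons decay at exactly the rate of free fermions.
\item For unequal masses on the line the exponent depends on the masses, but not on the potentials. For $N=3$ it is $a=1+\pi/\theta$, where $\theta$ is the largest of the angles $\arctan\sqrt{m_k(m_1+m_2+m_3)/(m_im_j)}$, $\{i,j,k\}=\{1,2,3\}$.
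\item In the plane, for any masses,
$$\gamma(t)\approx t^{-(N-1)}(\log t)^{-N(N-1)},\qquad \operatorname{rank}\Pi=1.$$
\end{enumerate}

The same analysis gives the threshold law for the spectral measure, and it characterizes the range of $\Pi$.

\begin{theorem}\label{thm:spec}
Assume \eqref{eq:V}, that zero is regular, and that $\sigma>a$.
\begin{enumerate}[i)]
\item On $(0,\infty)$ the spectral measure of $H$ has a norm continuous density $\mathsf E'(E):L^{2,\sigma}\to L^{2,-\sigma}$. In this norm,
$$
\lim_{E\to0^+}\frac{E\,\mathsf E'(E)}{\gamma(1/E)}=\frac{\Pi}{\Gamma(a)}.
$$
\item Every solution of $H\Omega=0$ with $\|\Omega\|_{L^2(B_L)}=O(\gamma(L^2)^{-1/2})$ is a linear combination of the $\Omega_\Lambda$. In particular, \eqref{eq:Omega} determines $\Omega_\Lambda$.
\end{enumerate}
\end{theorem}

Decay exponents that are quadratic in $N$ were found by del Campo for free fermions and impenetrable bosons \cite{dC1}, and for the Calogero--Sutherland model \cite{dC2}. In that model the inverse square tail makes the exponent depend on the coupling. Pons, Sokolovski and del Campo \cite{PSdC}, studying escape from a trap, raise the question of the exponents for interactions of finite strength and in higher dimensions. Theorem~\ref{thm:main} answers it for untrapped systems with $d\leq2$ and a regular threshold. For the integrable Lieb--Liniger gas, the appearance of a fermionic profile under free expansion was shown in \cite{JPGB}.

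The same powers and logarithms are familiar from the probability that random walks do not collide. See \cite{KM,DW,Ka} for the line and for cones, and \cite{CK,CMP} for the plane. Those results concern diffusions with killing. They do not control the oscillatory evolution $e^{-itH}$, and we do not use them. We do not treat systems with bound states or virtual levels, nor external potentials.

Our proof does not expand the resolvent. We first find the asymptotics of $e^{-tH}$. For this we use the self-similar variables of Escobedo and Kavian \cite{EK} together with a Hardy inequality, as Krej\v ci\v r\'ik and Zuazua did in \cite{KZ}. The functions $J_\Lambda$, which for $d=2$ are products of Jastrow type \cite{Ja}, give approximate ground states in these variables. Their errors are square integrable in logarithmic time, so no analysis of multiple collisions is needed. We then pass to $e^{-itH}$ with a Mourre estimate that is uniform over all dyadic energies. Estimates of this kind for metric perturbations of the Laplacian appear in \cite{BH,BB}. In the $N$-body setting the required input is that a state of energy $\lambda^2$ has potential energy $o(\lambda^2)$.

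In Section~\ref{sec:reg} we prove the Hardy inequality and this bound on the potential energy. Section~\ref{sec:heat} treats the heat evolution. In Section~\ref{sec:dyadic} we prove decay estimates on dyadic energy intervals, and in Section~\ref{sec:proof} we sum them to obtain Theorem~\ref{thm:main} and the first part of Theorem~\ref{thm:spec}. Section~\ref{sec:class} classifies the zero energy solutions. From now on \eqref{eq:V} holds, without loss of generality with $\beta<3$, and zero is regular. Constants may depend on $N$, the masses and the potentials.

\section{Quadratic form bounds when zero is regular}\label{sec:reg}

Let $\omega(r)=\la r\ra^{-2}$ if $d=1$, and $\omega(r)=\la r\ra^{-2}f(r)^{-2}$ if $d=2$. Define
$$
U(x)=\sum_{ij\in\cE}\omega(x_{ij}),\qquad W(x)=\sum_{ij\in\cE}\la x_{ij}\ra^{-\beta}.
$$
Dilations act on each $x_{ij}$ separately, so \eqref{eq:V} gives
\begin{equation}\label{eq:VW}
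|(x\cdot\nabla)^kV|\les_k W\les U,\qquad k\geq0.
\end{equation}

\begin{lemma}\label{lem:hardy}
As quadratic forms on $H^1(X)$, we have $H_0+U\les H\les H_0+U$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:VW}. For the lower bound fix $ij\in\cE$. On the orthogonal complement of $X_{ij}=\{x_{ij}=0\}$ we use the coordinate $r=x_{ij}$. The Laplacian there is $\kappa\Delta_r$ with $\kappa>0$.

We first show that $\int V_{ij}>0$, compare \cite{Si}. We may assume $\epsilon<1$. The form
$$q(u)=(1-\epsilon)\kappa\|\nabla u\|^2+\int V_{ij}|u|^2,\qquad u\in C_c^\infty(\R^d),$$
is nonnegative. For $N=2$ this is the hypothesis. For $N\geq3$, pick $y\in X_{ij}$ with $y_{kl}\neq0$ for all other pairs. Test $(1-\epsilon)H_0+V\geq0$ on the product of $u$ and a normalized bump on $X_{ij}$ of radius $\sqrt L$ centered at $Ly$, and let $L\to\infty$.

Since $d\leq2$, there are cutoffs $0\leq\zeta_L\leq1$, equal to one for $|r|\leq L$, with $\|\nabla\zeta_L\|\to0$. For real $u\in C_c^\infty$ and $\tau\in\R$, the limit of $q(\zeta_L+\tau u)$ gives
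$$
\int V_{ij}+2\tau\int V_{ij}u+\tau^2q(u)\geq0.
$$
Thus $\int V_{ij}\geq0$. Equality would force $\int V_{ij}u=0$ for all $u$, which is excluded.

Let $\bar u$ be the mean of $u\in H^1(\R^d)$ over the unit ball. The Poincar\'e inequality on a ball and the Hardy inequality outside it give $\int\omega|u-\bar u|^2\les\|\nabla u\|^2$. We write $u=\bar u+(u-\bar u)$ and use $|V_{ij}|\les\omega\in L^1$. This yields
$$
\tfrac12|\bar u|^2\int V_{ij}\leq\int V_{ij}|u|^2+C\|\nabla u\|^2,\qquad \int\omega|u|^2\les|\bar u|^2+\|\nabla u\|^2.
$$
Therefore, for some $c>0$,
\begin{equation}\label{eq:pair}
c\,\omega(x_{ij})\leq V_{ij}(x_{ij})+CH_0.
\end{equation}
Summing over $\cE$ gives $cU\leq H+CH_0$, and $H_0\leq\epsilon^{-1}H$.
\end{proof}

\begin{rmk}\label{rmk:weak}
The proof of \eqref{eq:pair} used only \eqref{eq:V} and $\int V_{ij}>0$. So if all these integrals are positive, zero is regular for $H_0+gV$ when $g>0$ is small.
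\end{rmk}

Lemma~\ref{lem:hardy} bounds the potential energy of a state by its total energy. At low energy one can do better. We use an Agmon type argument, in the spirit of the threshold estimates in \cite{BBV}.

\begin{lemma}\label{lem:small}
As $\lambda\to0$, we have $\la\psi,W\psi\ra=o(\lambda^2)$ uniformly over unit vectors $\psi$ in the range of $\one_{[0,\lambda^2]}(H)$.
\end{lemma}

\begin{proof}
Let $\varrho(x)=\min_{ij\in\cE}\la x_{ij}\ra$ and $\theta=(1+\log\varrho)^{-\eta}$. Then $\theta\leq1$ is Lipschitz, and $|\nabla\theta|^2\leq C\eta^2\theta^2U$ with $C$ independent of $\eta$. Consider the identity
$$
\la\theta\psi,H\theta\psi\ra=\operatorname{Re}\la\theta^2\psi,H\psi\ra+\int|\nabla\theta|^2|\psi|^2.
$$
By Lemma~\ref{lem:hardy} we can fix $\eta>0$ so small that the last term is at most half the left side. Since $W\les\theta^2U$, we obtain
$$
\la\psi,W\psi\ra\les\la\theta\psi,H\theta\psi\ra\leq2\lambda^2\|\theta\psi\|.
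$$
For every $L\geq1$, the function $U$ is bounded below on $\{\varrho\leq L\}$. Hence
$$
\|\theta\psi\|\leq(1+\log L)^{-\eta}+C_L\la\psi,U\psi\ra^{1/2}\leq(1+\log L)^{-\eta}+C_L'\lambda.
$$
Let $\lambda\to0$ and then $L\to\infty$.
\end{proof}

\section{The heat evolution for large time}\label{sec:heat}

The aim of this section is to prove the following.

\begin{prop}\label{prop:heat}
There are functions $\Omega_\Lambda$ with the properties listed in Theorem~\ref{thm:main} such that, for $a<b<\sigma$,
\begin{gather}
\|\la x/\sqrt t\,\ra^be^{-tH}\varphi\|\les\gamma(t)^{1/2}\|\varphi\|_{L^{2,\sigma}},\qquad t\geq2,\label{eq:heatbound}\\
\lim_{t\to\infty}\|\gamma(t)^{-1}e^{-tH}-\Pi\|_{L^{2,\sigma}\to L^{2,-\sigma}}=0.\label{eq:heatlim}
\end{gather}
\end{prop}

We change variables and then prove three lemmas. Let $\varphi\in C_c^\infty(X)$ and $u(t)=e^{-tH}\varphi$. Given $T_0=e^{s_0}$ with $s_0\geq1$, set $T=T_0+t=e^s$ and
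\begin{equation}\label{eq:z}
z(s,y)=\gamma(T)^{-1/2}\,T^{n/4}\,e^{|y|^2/8}\,u(t,\sqrt T y).
\end{equation}
Thus $\|z(s)\|=\gamma(T)^{-1/2}\|e^{|x|^2/8T}u(t)\|$. The potential and its derivatives are bounded, so $u$ and its derivatives are $O(e^{-|x|^2/5T})$ locally uniformly in $t$. Hence $z$ is smooth in $s$ with values in the Schwartz space.

For a potential $F$ write $F_s(y)=e^sF(e^{s/2}y)$. A direct computation gives
$$
\partial_sz=-\cL_sz,\qquad \cL_s=-\Delta+\frac{|y|^2}{16}+V_s-\nu(s).
$$
Here $\nu(s)=a/2$ if $d=1$, and $\nu(s)=a/2+M/s$ if $d=2$. Put
$$
\|w\|_s^2=\|\nabla w\|^2+\|\la y\ra w\|^2+\la w,U_sw\ra.
$$
We regard $\cL_s$ as a quadratic form on the functions for which this norm is finite. Lemma~\ref{lem:hardy} is invariant under scaling, so uniformly in $s\geq1$,
\begin{equation}\label{eq:garding}
\|w\|_s^2\les\la w,\cL_sw\ra+C\|w\|^2.
\end{equation}
If $d=1$, we rescale the inequality $|u(0)|^2\les\int_\R(|u'|^2+\omega|u|^2)$ to get
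\begin{equation}\label{eq:trace}
\|w\|_{L^2(X_{ij})}\les e^{-s/4}\|w\|_s,\qquad ij\in\cE.
\end{equation}

The approximate ground states of $\cL_s$ are
$$
\psi_\Lambda(s,y)=\gamma(T)^{1/2}\,T^{n/4}\,e^{-|y|^2/8}J_\Lambda(\sqrt Ty),\qquad\Lambda\in\cI.
$$
For each $s$ they are mutually orthogonal, and
\begin{equation}\label{eq:moment}
\la\psi_\Lambda(s),z(s)\ra=\la J_\Lambda,u(t)\ra.
\end{equation}
Differentiating, we find in the sense of distributions that
\begin{equation}\label{eq:res}
r_\Lambda:=\cL_s\psi_\Lambda-\partial_s\psi_\Lambda=\gamma(T)^{1/2}\,T^{n/4+1}\,e^{-|y|^2/8}(HJ_\Lambda)(\sqrt Ty).
\end{equation}
Let $\rho(s)=e^{-(\beta-2)s/4}$ if $d=1$, and $\rho(s)=1/s$ if $d=2$. In both cases $\rho\in L^2(1,\infty)$.

\begin{lemma}\label{lem:quasi}
As $s\to\infty$, the functions $\psi_\Lambda(s)$ converge in $L^2$ to the orthonormal family
$$
\psi_\Lambda^\infty=J_\Lambda e^{-|y|^2/8}\quad(d=1),\qquad \psi_\Lambda^\infty=(4\pi)^{-n/4}e^{-|y|^2/8}\quad(d=2).
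$$
Moreover, for $\Lambda,\Lambda'\in\cI$ and $s\geq1$,
$$
\|\partial_s\psi_\Lambda\|\les\rho^2,\qquad|\la r_\Lambda,w\ra|\les\rho\|w\|_s,\qquad|\la r_\Lambda,\psi_{\Lambda'}\ra|\les\rho^2.
$$
\end{lemma}

\begin{proof}
Let $d=1$. By homogeneity $\psi_\Lambda(s)=\psi_\Lambda^\infty$, and $r_\Lambda=e^{-|y|^2/8}(-\Delta+V_s)J_\Lambda$. Since $\Lambda$ is convex, a barrier at a supporting hyperplane and the interior gradient estimate give
$$
J_\Lambda(y)\les\operatorname{dist}(y,\partial\Lambda)|y|^{\mu-1},\qquad|\nabla J_\Lambda(y)|\les|y|^{\mu-1}.
$$
So $\Delta J_\Lambda$ is a measure on $\partial\Lambda$ with density $O(|y|^{\mu-1})$ with respect to surface measure. By \eqref{eq:trace}, its contribution to $\la r_\Lambda,w\ra$ is $O(e^{-s/4}\|w\|_s)$. This contribution vanishes for $w=\psi_{\Lambda'}$, since $\psi_{\Lambda'}=0$ on $X_{ij}$ for every $ij\in\cE$.

For the potential term, note that $\psi_\Lambda\les|y_{ij}|e^{-|y|^2/10}$ for each $ij\in\cE$, while $|V_s|\les\rho^2\sum|y_{ij}|^{-\beta}$. As $\beta<3$, we get $\int|V_s|\psi_\Lambda^2\les\rho^2$. Both bounds on $r_\Lambda$ now follow from the Cauchy--Schwarz inequality and $|V_s|\les U_s$.

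Let $d=2$. Then
$$
\psi_\Lambda=\psi_\Lambda^\infty\prod_{ij\in\cE}h(s,y_{ij}),\qquad h(s,r)=\frac2sf(e^{s/2}r).
$$
We have $h\les\la r\ra$, and $h\to1$ for $r\neq0$. This gives the convergence. If $e^{s/2}|r|\geq3$, then $h=1+\frac2s\log|r|$. Otherwise $\partial_sh=O(1/s)$ and $s\les1+|\log|r||$. In both cases $|\partial_sh|\les s^{-2}(1+|\log|r||)$, so $\|\partial_s\psi_\Lambda\|\les s^{-2}$.

The function $\Delta f$ has compact support, and $|\nabla f|\les\omega^{1/2}f$. Hence $|HJ_\Lambda|\les PJ_\Lambda$, where
$$
P=W+\sum_{ij\neq kl}\omega(x_{ij})^{1/2}\omega(x_{kl})^{1/2}\les U,
$$
and the sum runs over distinct pairs in $\cE$. By \eqref{eq:res}, $|r_\Lambda|\les P_s\psi_\Lambda$. By the Cauchy--Schwarz inequality it now suffices to show that $\int P_s\psi_\Lambda^2\les s^{-2}$. For the terms of $W_s$ this follows from
$$
\int_{\R^2}e^s\la e^{s/2}r\ra^{-\beta}h(s,r)^2\,dr=\frac4{s^2}\int_{\R^2}\la r\ra^{-\beta}f(r)^2\,dr.
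$$
For the other terms we use $e^{s/2}\omega(e^{s/2}r)^{1/2}h(s,r)\leq2/(s|r|)$. Each of them contributes at most
$$
\frac C{s^2}\int_X\frac{e^{-|y|^2/5}}{|y_{ij}||y_{kl}|}\,dy.
$$
The integral is finite because $y\mapsto(y_{ij},y_{kl})$ maps $X$ onto $\R^4$.
\end{proof}

\begin{lemma}\label{lem:gap}
There is $c>0$ such that, for all large $s$, we have $\la w,\cL_sw\ra\geq c\|w\|_s^2$ whenever $w\perp\psi_\Lambda(s)$ for all $\Lambda\in\cI$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $s_k\to\infty$ and unit vectors $w_k$, orthogonal to all $\psi_\Lambda(s_k)$, with $\la w_k,\cL_{s_k}w_k\ra\leq k^{-1}\|w_k\|_{s_k}^2$. By \eqref{eq:garding} the norms $\|w_k\|_{s_k}$ are bounded. So $\limsup\la w_k,\cL_{s_k}w_k\ra\leq0$, and a subsequence converges to some $w$ in $L^2$ and weakly in $H^1$. The limit is a unit vector orthogonal to all $\psi_\Lambda^\infty$.

Let $X'=X\setminus\bigcup_{ij\in\cE}X_{ij}$. Then $w\in H_0^1(X')$. For $d=1$ this follows from \eqref{eq:trace}. For $d=2$ it is automatic, since each $X_{ij}$ has codimension two.

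Let $q_s$ be the form of $-\Delta+V_s$. It is nonnegative, so for $g\in C_c^\infty(X')$,
$$
q_{s_k}(w_k)\geq2\operatorname{Re}q_{s_k}(w_k,g)-q_{s_k}(g)\longrightarrow2\operatorname{Re}\la\nabla w,\nabla g\ra-\|\nabla g\|^2.
$$
Here we used that $V_s\to0$ uniformly on the support of $g$. Letting $g\to w$ in $H^1$ gives $\liminf q_{s_k}(w_k)\geq\|\nabla w\|^2$. With Fatou's lemma and $\nu(s)\to a/2$, we conclude that
$$
\|\nabla w\|^2+\tfrac1{16}\||y|w\|^2\leq a/2.
$$

Now consider $-\Delta+|y|^2/16$ with Dirichlet conditions on $X'$. For $d=2$ its lowest eigenvalue is $n/4=a/2$, and it is simple. For $d=1$, the function $J_\Lambda e^{-|y|^2/8}$ is a positive eigenfunction on the cone $\Lambda$. It is therefore the simple ground state there, and its eigenvalue is $n/4+\mu_\Lambda/2$. In both cases the bottom of the spectrum is $a/2$, and the eigenspace is spanned by the $\psi_\Lambda^\infty$, $\Lambda\in\cI$. This contradicts the properties of $w$.
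\end{proof}

\begin{lemma}\label{lem:ode}
There are $T_*$ and a function $\delta(T_0)$, tending to zero as $T_0\to\infty$, with the following property. For $\varphi\in C_c^\infty(X)$ the limits
$$
\ell_\Lambda(\varphi)=\lim_{t\to\infty}\la J_\Lambda,e^{-tH}\varphi\ra,\qquad\Lambda\in\cI,
$$
exist. For $T_0\geq T_*$, with a constant independent of $T_0$ and $\varphi$,
\begin{equation}\label{eq:ode}
\sup_{s\geq s_0}\|z(s)\|\les\|z(s_0)\|,\qquad|\ell_\Lambda(\varphi)-\la J_\Lambda,\varphi\ra|\leq\delta(T_0)\|z(s_0)\|.
\end{equation}
Furthermore, $z(s)\to\sum_{\Lambda\in\cI}\ell_\Lambda(\varphi)\psi_\Lambda^\infty$ in $L^2$.
\end{lemma}

\begin{proof}
Write $z=z_0+z_1$, where $z_0(s)$ is the orthogonal projection of $z(s)$ onto the span of the $\psi_\Lambda(s)$. Since $\cL_s\psi_\Lambda=r_\Lambda+\partial_s\psi_\Lambda$, Lemmas~\ref{lem:quasi} and \ref{lem:gap} give for large $s$
$$
\la z,\cL_sz\ra\geq c\|z_1\|_s^2-C\rho\|z_0\|\|z_1\|_s-C\rho^2\|z_0\|^2.
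$$
Consequently
\begin{equation}\label{eq:energy}
\frac d{ds}\|z\|^2\leq-c\|z_1\|_s^2+C\rho^2\|z\|^2.
\end{equation}
As $\rho\in L^2$, Gronwall's inequality yields
\begin{equation}\label{eq:gronwall}
\sup_{s\geq s_0}\|z(s)\|^2+\int_{s_0}^\infty\|z_1\|_s^2\,ds\les\|z(s_0)\|^2.
\end{equation}
Next,
$$
\Big|\frac d{ds}\la\psi_\Lambda,z\ra\Big|=|\la r_\Lambda,z\ra|\les\rho\|z_1\|_s+\rho^2\|z\|.
$$
By \eqref{eq:gronwall}, the integral of the right side over $(s_0,\infty)$ is at most $C\|\rho\|_{L^2(s_0,\infty)}\|z(s_0)\|$. In view of \eqref{eq:moment}, this proves that $\ell_\Lambda(\varphi)$ exists and that \eqref{eq:ode} holds. It also shows that $z_0(s)\to\sum\ell_\Lambda(\varphi)\psi_\Lambda^\infty$.

By \eqref{eq:energy}, the derivative of $\|z\|^2$ is bounded above by an integrable function, so $\|z\|^2$ has a limit. Hence $\|z_1\|^2=\|z\|^2-\|z_0\|^2$ has a limit, and by \eqref{eq:gronwall} this limit is zero.
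\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:heat}]
Let $\varphi$ be supported in $B_L$, where $L^2\geq T_*$, and take $T_0=L^2$. Then $\|z(s_0)\|\les\gamma(L^2)^{-1/2}\|\varphi\|$. By \eqref{eq:ode} and duality, $\ell_\Lambda=\la\Omega_\Lambda,\cdot\ra$ for a function $\Omega_\Lambda\in L^2_{\rm loc}$ that satisfies \eqref{eq:Omega}. In particular $\Omega_\Lambda\in L^{2,-\sigma}$ for $\sigma>a$. The $J_\Lambda$ are mutually orthogonal on $B_L$, so the $\Omega_\Lambda$ are linearly independent.

We have $\Omega_\Lambda\geq0$ because $e^{-tH}$ preserves positivity. The function $\la J_\Lambda,e^{-tH}\varphi\ra$ converges, and its derivative converges to $-\ell_\Lambda(H\varphi)$. So $\ell_\Lambda(H\varphi)=0$, that is, $H\Omega_\Lambda=0$. By elliptic regularity and Harnack's inequality, $\Omega_\Lambda$ is smooth and positive.

To prove \eqref{eq:heatbound}, put $T_k=4^kT_*$ for $k\geq0$. Split $\varphi\in L^{2,\sigma}$ into dyadic pieces $\varphi_k$ supported in $\{|x|^2\leq T_k\}$, with $\|\varphi_k\|\les T_k^{-\sigma/2}\|\varphi\|_{L^{2,\sigma}}$. The first bound in \eqref{eq:ode}, started at $T_k$, extends to $\varphi_k$ by density. Since $\la x/\sqrt t\,\ra^b\les(1+T_k/t)^{b/2}e^{|x|^2/8(t+T_k)}$, it gives
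$$
\|\la x/\sqrt t\,\ra^be^{-tH}\varphi_k\|^2\les\Big(1+\frac{T_k}t\Big)^b\frac{\gamma(t+T_k)}{\gamma(T_k)}\|\varphi_k\|^2\les\gamma(t)T_k^b\|\varphi_k\|^2.
$$
For the last step, consider $T_k\leq t$ and $T_k\geq t$ separately, and use that $\gamma$ is decreasing with $\gamma(\tau)\gtrsim\tau^{-b}$. Taking square roots and summing in $k$ proves \eqref{eq:heatbound}.

Now let $\varphi,\tilde\varphi\in C_c^\infty$, with corresponding functions $z,\tilde z$. By \eqref{eq:z} and Lemma~\ref{lem:ode},
$$
\frac{\la\varphi,e^{-2tH}\tilde\varphi\ra}{\gamma(T)}=\la z,e^{-|y|^2/4}\tilde z\ra\longrightarrow2^{-a}\la\varphi,\Pi\tilde\varphi\ra,
$$
since $\la\psi_\Lambda^\infty,e^{-|y|^2/4}\psi_{\Lambda'}^\infty\ra=2^{-a}\delta_{\Lambda\Lambda'}$ by homogeneity. Also $\gamma(2t)/\gamma(T)\to2^{-a}$.

Fix $\sigma'\in(a,\sigma)$. By \eqref{eq:heatbound} for this weight, the operators $\gamma(t)^{-1}e^{-tH}:L^{2,\sigma'}\to L^{2,-\sigma'}$ are uniformly bounded for $t\geq4$. So they converge weakly to $\Pi$. The operator $e^{-H}$ maps $L^{2,\sigma}$ boundedly into $L^{2,\sigma}\cap H^1$, hence compactly into $L^{2,\sigma'}$. Writing $e^{-tH}=e^{-H}e^{-(t-2)H}e^{-H}$, we see that the convergence holds in norm from $L^{2,\sigma}$ to $L^{2,-\sigma}$. This is \eqref{eq:heatlim}.
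\end{proof}

\section{Decay estimates on dyadic energy intervals}\label{sec:dyadic}

We turn to the unitary group. The main estimate of this section holds with one constant for all dyadic energies.

\begin{prop}\label{prop:dyadic}
Let $\chi\in C_c^\infty((\frac14,4))$ and $b>0$. Uniformly in $\lambda\in2^\Z$ and $t\in\R$,
$$
|\la g,e^{-itH}\chi(H/\lambda^2)\tilde g\ra|\les\la\lambda^2t\ra^{-b}\Big(\|\la\lambda x\ra^bg\|\,\|\tilde g\|+\|g\|\,\|\la\lambda x\ra^b\tilde g\|\Big).
$$
\end{prop}

Let $p=-i\nabla$ and $A=\frac12(x\cdot p+p\cdot x)$, so that
\begin{equation}\label{eq:comm}
i[H,A]=2H-(2V+x\cdot\nabla V).
\end{equation}
We rely on two known results. The first combines the $N$-body Mourre estimate with the absence of positive eigenvalues and thresholds.

\begin{theorem}[\cite{PSS,FH1,FH2}]\label{thm:mourre}
Assume \eqref{eq:V}. Every $E>0$ lies in an open interval $I$ such that $\one_I(H)\,i[H,A]\,\one_I(H)\geq\theta\one_I(H)$ for some $\theta>0$.
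\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{HSS}}]\label{thm:hss}
Let $\mathsf H$ and $\mathsf A$ be self-adjoint operators on a Hilbert space. Suppose that for each $g\in C_c^\infty(\R)$ all iterated commutators of $g(\mathsf H)$ with $\mathsf A$ are bounded. Suppose also that $\one_I(\mathsf H)\,i[\mathsf H,\mathsf A]\,\one_I(\mathsf H)\geq\theta\one_I(\mathsf H)$ for an open interval $I$. Then for $g\in C_c^\infty(I)$, $0<\vartheta<\theta$ and $b>0$,
$$
\|\one(\mathsf A<c+\vartheta t)\,e^{-it\mathsf H}g(\mathsf H)\,\one(\mathsf A>c)\|\les t^{-b},\qquad t\geq1,
$$
uniformly in $c\in\R$.
\end{theorem}

A unitary dilation takes $H/\lambda^2$ to $H_\lambda=-\Delta+\lambda^{-2}V(x/\lambda)$ and $\lambda x$ to $x$, and it leaves $A$ unchanged. We check the hypotheses of Theorem~\ref{thm:hss} uniformly in $\lambda$.

\begin{lemma}\label{lem:comm}
Let $g\in C_c^\infty(\R)$ and $b\geq0$. Each iterated commutator of $g(H_\lambda)$ with $A$ is bounded uniformly in $\lambda>0$. So is $\la A\ra^bg(H_\lambda)\la x\ra^{-b}$.
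\end{lemma}

\begin{proof}
Let $x^1,\dots,x^n$ be orthonormal coordinates on $X$, and let $R=(H_\lambda+1)^{-1}$. We compute on the Schwartz space, which is preserved by $R$ and is a core for all powers of $A$. Let $\mathfrak A$ be the algebra of $\lambda$-dependent operators on this space which, together with each of their iterated commutators with $A,x^1,\dots,x^n$, are bounded on $L^2$ uniformly in $\lambda$. Let
$$
\mathfrak S=\{S\in\mathfrak A:\ p_lS\in\mathfrak A\text{ for all }l\}.
$$
If $S\in\mathfrak S$, then $[x^l,S]\in\mathfrak S$.

We claim that $R\in\mathfrak S$. An iterated commutator of $H_\lambda$ is a linear combination of $\Delta$, the $p_l$, the identity, and the functions $\lambda^{-2}((x\cdot\nabla)^kV)(x/\lambda)$. By \eqref{eq:VW} and the rescaled Lemma~\ref{lem:hardy}, these are form bounded by $H_\lambda+1$, uniformly in $\lambda$. An iterated commutator of $R$ is a linear combination of products $RY_1R\cdots Y_kR$ with $Y_1,\dots,Y_k$ of this type. Each product equals $R^{1/2}BR^{1/2}$ with $B$ uniformly bounded. The operators $p_lR^{1/2}$ are uniformly bounded, and the commutators of $p_l$ are multiples of $p_l$ or of the identity. The claim follows.

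Next we show by induction on $j$ that, for $S_1,\dots,S_k\in\mathfrak S$ and $j\leq k$,
\begin{equation}\label{eq:AS}
A^jS_1\cdots S_k=\sum_{|\alpha|\leq j}B_\alpha x^\alpha,\qquad B_\alpha\in\mathfrak A.
\end{equation}
The case $j=0$ is clear. For the inductive step, note that
$$
AS_1=\sum_l(p_lS_1)x^l+\sum_lp_l[x^l,S_1]+\tfrac{in}2S_1=\sum_lB_lx^l+B_0
$$
with $B_l,B_0\in\mathfrak A$. Commute the factors $B_l,B_0$ to the left of $A^{j-1}$, and commute $x^l$ to the right of $S_2\cdots S_k$. What remains in the middle is a power of $A$ of order at most $j-1$, followed by $k-1$ elements of $\mathfrak S$. The inductive hypothesis applies to it, and \eqref{eq:AS} follows. In particular, $\la A\ra^kR^k\la x\ra^{-k}$ is uniformly bounded.

By Duhamel's formula, the $k$-fold commutator of $e^{i\tau R}$ with $A$ is $O(\la\tau\ra^k)$. By Fourier inversion, $G(R)$ has uniformly bounded iterated commutators with $A$ for every $G\in C_c^\infty(\R)$. Since $H_\lambda\geq0$, for each $k\geq0$ we may write $g(H_\lambda)=G_k(R)R^k$ with $G_k\in C_c^\infty(\R)$. Taking $k=0$ proves the first assertion. Taking $k=b$ proves the second for integer $b$, and complex interpolation gives it for all $b\geq0$.
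\end{proof}

\begin{lemma}\label{lem:mourre}
Let $I=(\frac18,8)$. There is $\lambda_0\in(0,1)$ such that, for $\lambda\notin[\lambda_0,\lambda_0^{-1}]$,
$$
\one_I(H_\lambda)\,i[H_\lambda,A]\,\one_I(H_\lambda)\geq\tfrac18\one_I(H_\lambda).
$$
\end{lemma}

\begin{proof}
Let $\psi$ be a unit vector in the range of $\one_I(H/\lambda^2)$. By \eqref{eq:comm} and \eqref{eq:VW},
$$
\lambda^{-2}\la\psi,i[H,A]\psi\ra\geq\tfrac14-C\lambda^{-2}\la\psi,W\psi\ra.
$$
The last term tends to zero uniformly in $\psi$. As $\lambda\to\infty$ this holds because $W$ is bounded, and as $\lambda\to0$ it holds by Lemma~\ref{lem:small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dyadic}]
After the dilation we have to bound $\la g,e^{-itH_\lambda}\chi(H_\lambda)\tilde g\ra$, with $t$ in place of $\lambda^2t$ and $x$ in place of $\lambda x$. The case $|t|\leq1$ is trivial, and negative times follow by taking adjoints. So let $t\geq1$.

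Apply Theorem~\ref{thm:hss} to $\mathsf H=\bigoplus H_\lambda$ and $\mathsf A=\bigoplus A$, where the sums run over all dyadic $\lambda\notin[\lambda_0,\lambda_0^{-1}]$. Its hypotheses hold by Lemmas~\ref{lem:comm} and \ref{lem:mourre}. With $c=-\vartheta t/2$ and $Q_t=\one(|A|<\vartheta t/2)$, we obtain
\begin{equation}\label{eq:minvel}
\|Q_te^{-itH_\lambda}\chi(H_\lambda)Q_t\|\les t^{-b},
\end{equation}
uniformly over these $\lambda$. Only finitely many dyadic $\lambda$ remain. For each of them, split $\chi$ by a finite partition of unity and apply Theorems~\ref{thm:mourre} and \ref{thm:hss} to each piece. After decreasing $\vartheta$, \eqref{eq:minvel} holds for all $\lambda\in2^\Z$.

Choose a real $\chi_1\in C_c^\infty(\R)$ equal to one on the support of $\chi$. Put $g_1=\chi_1(H_\lambda)g$ and $\tilde g_1=\chi_1(H_\lambda)\tilde g$. By \eqref{eq:minvel},
$$
|\la g,e^{-itH_\lambda}\chi(H_\lambda)\tilde g\ra|\les t^{-b}\|g\|\|\tilde g\|+\|(1-Q_t)g_1\|\|\tilde g\|+\|g\|\|(1-Q_t)\tilde g_1\|.
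$$
By Lemma~\ref{lem:comm}, $\|(1-Q_t)g_1\|\les t^{-b}\|\la A\ra^bg_1\|\les t^{-b}\|\la x\ra^bg\|$. The same bound holds for $\tilde g_1$.
\end{proof}

\section{The Schr\"odinger evolution for small and large energy}\label{sec:proof}

Fix $a<b<\sigma$. In this section all operator norms and limits are taken from $L^{2,\sigma}$ to $L^{2,-\sigma}$. Choose $\chi\in C_c^\infty((\frac14,4))$, positive on $[\frac12,2]$, with $\sum_{j\in\Z}\chi(4^{-j}E)=1$ for $E>0$. Since $H\geq\epsilon H_0$, the operator $H$ is nonnegative and has trivial kernel. Therefore, strongly on $L^2$,
$$
e^{-itH}=\sum_{\lambda\in2^\Z}K_\lambda(t),\qquad K_\lambda(t)=e^{-itH}\chi(H/\lambda^2).
$$

\begin{lemma}\label{lem:pieces}
For all $t\in\R$,
$$
\|K_\lambda(t)\|\les\begin{cases}\gamma(\lambda^{-2})\la\lambda^2t\ra^{-b},&\lambda\leq\frac12,\\ \lambda^b\la\lambda^2t\ra^{-b},&\lambda\geq1.\end{cases}
$$
\end{lemma}

\begin{proof}
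For $\lambda\geq1$, use Proposition~\ref{prop:dyadic} and $\la\lambda x\ra\leq\lambda\la x\ra$. For $\lambda\leq\frac12$, let $\tilde\chi(E)=e^{2E}\chi(E)$ and write
$$
K_\lambda(t)=e^{-H/\lambda^2}\,e^{-itH}\tilde\chi(H/\lambda^2)\,e^{-H/\lambda^2}.
$$
Apply Proposition~\ref{prop:dyadic} to the middle factor, and \eqref{eq:heatbound} at time $\lambda^{-2}$ to the outer ones.
\end{proof}

The limit of each piece is found by Karamata's argument.

\begin{lemma}\label{lem:karamata}
If $F\in C_c((0,\infty))$, then
$$
\lim_{t\to\infty}\gamma(t)^{-1}F(tH)=\frac\Pi{\Gamma(a)}\int_0^\infty F(E)E^{a-1}\,dE.
$$
The convergence is uniform when $e^EF(E)$ ranges over a compact set in the supremum norm.
\end{lemma}

\begin{proof}
For $F(E)=e^{-kE}$ with $k\geq1$, the formula follows from \eqref{eq:heatlim}, since $\gamma(kt)/\gamma(t)\to k^{-a}$. For any $F$ we have $F(tH)=e^{-tH/2}(e^EF)(tH)e^{-tH/2}$. So \eqref{eq:heatbound} gives
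$$
\gamma(t)^{-1}\|F(tH)\|\les\sup_{E\geq0}|e^EF(E)|,\qquad t\geq4.
$$
The right side of the claimed formula obeys the same bound. By the Weierstrass theorem, $e^EF(E)$ is a uniform limit of polynomials in $e^{-E}$ on $[0,\infty)$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The functions $\Omega_\Lambda$ were constructed in Proposition~\ref{prop:heat}. Let $t\geq2$. By Lemma~\ref{lem:pieces}, the large energies contribute
$$
\sum_{\lambda\geq1}\|K_\lambda(t)\|\les t^{-b}=o(\gamma(t)).
$$
For the small energies, fix $\eta>0$ with $a+\eta<b$. The definition of $\gamma$ gives $\gamma(\lambda^{-2})\les\gamma(t)(\lambda^2t)^a\la\lambda^2t\ra^\eta$ for $\lambda\leq\frac12$. Hence
\begin{equation}\label{eq:dom}
\gamma(t)^{-1}\|K_\lambda(t)\|\les(\lambda^2t)^a\la\lambda^2t\ra^{\eta-b}.
\end{equation}

Write $t=4^k\tau$ with $\tau\in[1,4]$, and write $\lambda=2^{j-k}$. Then
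$$
K_\lambda(t)=F_{j,\tau}(4^kH),\qquad F_{j,\tau}(E)=e^{-i\tau E}\chi(4^{-j}E).
$$
The right side of \eqref{eq:dom} is $O(4^{ja}\la4^j\ra^{\eta-b})$, which is summable over $j\in\Z$. By Lemma~\ref{lem:karamata} and dominated convergence, uniformly in $\tau\in[1,4]$,
$$
\lim_{k\to\infty}\frac{e^{-i4^k\tau H}}{\gamma(4^k)}=\frac\Pi{\Gamma(a)}\sum_{j\in\Z}\int_0^\infty e^{-i\tau E}\chi(4^{-j}E)E^{a-1}\,dE=(i\tau)^{-a}\,\Pi.
$$
To justify the last equality, replace $i\tau$ by $\varepsilon+i\tau$. The series then equals $\Gamma(a)(\varepsilon+i\tau)^{-a}$ for $\varepsilon>0$, and integration by parts shows that it converges uniformly for $\varepsilon\geq0$. Finally, $\gamma(4^k\tau)/\gamma(4^k)\to\tau^{-a}$ uniformly in $\tau$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}, part i)]
Since $b>a\geq1$, Lemma~\ref{lem:pieces} shows that $K_\lambda(t)$ is integrable in $t$. By Fourier inversion, the spectral measure has a continuous density on $(0,\infty)$, and
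$$
\frac{\lambda^2\chi(E)\,\mathsf E'(\lambda^2E)}{\gamma(\lambda^{-2})}=\frac1{2\pi}\int_\R e^{i\tau E}\,\frac{K_\lambda(\tau/\lambda^2)}{\gamma(\lambda^{-2})}\,d\tau,\qquad\lambda\leq\tfrac12.
$$
The integrand is $O(\la\tau\ra^{-b})$, and Lemma~\ref{lem:karamata} gives its limit as $\lambda\to0$. So the right side converges, uniformly in $E$, to $\chi(E)E^{a-1}\Pi/\Gamma(a)$. We restrict to $E\in[\frac12,2]$, divide by $\chi(E)$, and use $\gamma(\lambda^{-2}E^{-1})/\gamma(\lambda^{-2})\to E^a$. This proves the claim, because the intervals $[\frac12\lambda^2,2\lambda^2]$ cover all small energies.
\end{proof}

\section{Classification of zero energy solutions}\label{sec:class}

It remains to show that the $\Omega_\Lambda$ span all zero energy solutions with their rate of growth.

\begin{proof}[Proof of Theorem~\ref{thm:spec}, part ii)]
Let $H\Omega=0$ and $\|\Omega\|_{L^2(B_L)}=O(\gamma(L^2)^{-1/2})$. Summing over dyadic annuli gives $\|e^{-|x|^2/8T}\Omega\|\les\gamma(T)^{-1/2}$ for large $T$.

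Let $\varphi\in C_c^\infty(X)$. Then $e^{-tH}\varphi$ is differentiable in $t$ with values in the Schwartz space, so $\la\Omega,e^{-tH}\varphi\ra$ is constant. With $z$ as in \eqref{eq:z},
$$
|\la\Omega,\varphi\ra|\leq\|e^{-|x|^2/8T}\Omega\|\,\|e^{|x|^2/8T}e^{-tH}\varphi\|\les\|z(s)\|.
$$
If $\la\Omega_\Lambda,\varphi\ra=0$ for all $\Lambda\in\cI$, then $z(s)\to0$ by Lemma~\ref{lem:ode}, and so $\la\Omega,\varphi\ra=0$. Thus the functional $\la\Omega,\cdot\ra$ vanishes on the common kernel of the finitely many functionals $\la\Omega_\Lambda,\cdot\ra$. It is therefore a linear combination of them.

By \eqref{eq:Omega}, a nonzero combination of the $\Omega_\Lambda$ has norm comparable to $\gamma(L^2)^{-1/2}$ in $L^2(B_L)$. This gives the uniqueness of $\Omega_\Lambda$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
By \eqref{eq:Omega}, $\|\Omega_\Lambda\|_{L^2(B_L)}\gtrsim L^a$, so $\Omega_\Lambda\notin L^{2,-a}$. Suppose that $\|e^{-itH}\|_{L^{2,a}\to L^{2,-a}}\les\gamma(t)$. Letting $t\to\infty$ in Theorem~\ref{thm:main} would give $\sum_\Lambda|\la\Omega_\Lambda,\varphi\ra|^2\les\|\varphi\|_{L^{2,a}}^2$ for all $\varphi\in C_c^\infty$, which is impossible. Hence the range $\sigma>a$ is optimal.
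\end{rmk}

\end{document}
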